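# Finite elements for rough coefficients: bounded local dimension in the plane, log log(1/H) in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known optimal-order multiscale methods for general bounded measurable coefficients use a power of $\log(1/H)$ shape functions on each element of a mesh of size $H$. We determine how many are needed. For diffusion problems in two dimensions, a bounded number suffices at every order of convergence. In three dimensions no bounded number suffices, and the sharp order is $\log\log(1/H)$. The $\log\log$ upper bound also holds for heterogeneous Stokes problems, with exactly divergence-free discrete velocities. Our spaces have stable bases supported on one layer of elements.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded connected Lipschitz polytope, and let $\Lambda\ge1$. We consider two problems with measurable coefficients.

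**(D) Diffusion.** Here $V=V^\circ=H^1_0(\Omega)$ and $a(u,v)=\int A\nabla u\cdot\nabla v$, where $A$ is symmetric and $\Lambda^{-1}\le A\le\Lambda$.

**(S) Stokes.** Here $V=H^1_0(\Omega)^d$, $V^\circ=\{v\in V:\operatorname{div}v=0\}$ and $a(u,v)=\int\nu\nabla u:\nabla v+\sigma u\cdot v$, where $\Lambda^{-1}\le\nu\le\Lambda$ and $0\le\sigma\le\Lambda$.

In both cases $u=u_f\in V^\circ$ solves $a(u,v)=(f,v)$ for all $v\in V^\circ$. For (S), $p$ denotes the mean-zero pressure.

A *mesh* $\mathcal T$ of size $H\le1/2$ is a conforming triangulation by closed simplices of diameter at most $H$ and inradius at least $c_0H$. We write $x_T$ for the incentre of $T$, and $\omega_T$ for the union of the elements meeting $T$. Let $\Pi$ be the $L^2$-projection onto piecewise constants, and let $Q_H$ be the space of piecewise constants with mean zero.

The symbol $\|\cdot\|_U$ denotes the $L^2(U)$-norm. Constants $c,C>0$ depend only on $\Omega,\Lambda,c_0$ and the fixed parameters $s,\theta,M$ introduced below.

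The **local dimension** of a space $X$ of piecewise $H^1$ functions is $\max_T\dim X|_T$. If $X$ has $\mu$ basis functions per element, each supported on $\ell$ layers of elements, then its local dimension is $O(\mu\ell^d)$. So is the number of nonzero entries in each row of the stiffness matrix.

For smooth problems, classical finite elements achieve the energy error $O(H^{s+1})\|f\|_{H^s}$ with bounded local dimension. We ask which local dimension is needed when the coefficients are only measurable and the space may be adapted to them.

### 1.2 Previous results

The following local dimensions are known to suffice for an error of algebraic order in $H$.

| Method | Local dimension |
|---|---|
| AL basis [8] | $(\log 1/H)^{d+1}$ |
| Localized orthogonal decomposition (LOD) [15], at high order [14], for (S) [9] | $(\log 1/H)^{d}$ |
| Spectral generalized finite elements [3], with the analysis of [13] | $(\log 1/H)^{d}$ |
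| The same for (D), with the width estimate of [10] | $(\log 1/H)^{d-1}$ |

The last line follows from the bound $\exp(-cn^{1/(d-1)})$ for the widths of local solution spaces. It is proved by Hauck, Ma and Peterseim [10], who credit an earlier proof to Jin. They also deduce the local super-localization rate conjectured in [11]. Bounded local dimension was known under additional hypotheses on the coefficient [2, 19].

In the other direction, Ye [20] showed that bounded local dimension is impossible if each basis function may use the coefficient on only a bounded number of layers. He leaves open the *support-only problem*: can bounded supports and a bounded number of basis functions per element give the optimal rate when the whole coefficient may be used?

### 1.3 New results

**Theorem 1 (construction).** Fix $s\in\mathbb N_0$ and $\theta\in(0,1]$. There are $n_0,c,C$ such that, for (D) and (S), every admissible coefficient, every mesh and every $n\ge n_0$, there is a space $X=\bigoplus_TX_T\subset V$ with the following properties.

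1. Functions in $X_T$ are supported in $\omega_T$. Both $\dim X_T$ and the local dimension of $X$ are at most $n$.
2. For all $f\in H^s(\Omega)$, the Galerkin solution $u_H\in X$ satisfies
$$
\|\nabla(u-u_H)\|_\Omega\le C\,\Gamma\,(Hn^{-1/d})^{s+1}\|f\|_{H^s},\qquad
\Gamma=\begin{cases}1&\text{for (D) with }d=2,\\ H^{-\exp(-cn)}&\text{otherwise.}\end{cases}\tag{1}
$$
3. For (S), the Galerkin method uses the pair $X\times Q_H$, which is uniformly inf-sup stable. We have $\operatorname{div}u_H=0$. An elementwise post-processed pressure has $L^2$-error bounded by the right side of (1).
4. If each $X_T$ is given an $a$-orthonormal basis, the matrix of $a$ has condition number at most $CH^{-2}$.
5. $X_T$ depends only on the coefficients in $B(x_T,CH^{1-\theta})$.

For (D), define the best possible error
$$
E_s(\mathcal T,n)=\sup_A\ \inf_X\ \sup_{\|f\|_{H^s}=1}\ \inf_{v\in X}\Big(\sum_T\|\nabla(u_f-v)\|_T^2\Big)^{1/2}.
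$$
Here $X$ ranges over all spaces of local dimension at most $n$, conforming or not.

**Theorem 2 (lower bound).** Let $d=3$. There is an absolute constant $\Lambda_0$ such that, for $\Lambda\ge\Lambda_0$, all sufficiently small $H$ and all $n\ge1$,
$$
E_s(\mathcal T,n)\ge c\,H^{-\exp(-8n)}\,(Hn^{-1/3})^{s+1}.
$$
This remains true if the supremum is restricted to smooth scalar coefficients.

Thus the form of the factor $\Gamma$ in (1) is sharp.

**Corollary 3.** The least local dimension that guarantees the error $O(H^{s+1})\|f\|_{H^s}$ for every admissible coefficient is

- $O(1)$ for (D) with $d=2$;
- of exact order $\log\log(1/H)$ for (D) with $d=3$ and $\Lambda\ge\Lambda_0$;
- $O(\log\log(1/H))$ for (S).

In all cases, the error $O(h^{s+1})\|f\|_{H^s}$ is attained with $O(h^{-d})$ basis functions whose supports have diameter $O\big(h(\log\log 1/h)^{1/d}\big)$.

*Proof.* We have $\Gamma\le e$ when $n\ge c^{-1}\log\log(1/H)$. If $n\le\frac19\log\log(1/H)$, Theorem 2 gives
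$$
E_s/H^{s+1}\ge cn^{-(s+1)/3}\exp\big((\log 1/H)^{1/9}\big)\to\infty .
$$
For the last assertion, apply Theorem 1 with $n\simeq\log\log(1/h)$ and $H\simeq hn^{1/d}$. ∎

For the admissible spaces of [20, Definition 2.1], the answer to the support-only problem is therefore yes in two dimensions and no in three. For Stokes problems, the $\log(1/h)$ support layers of Hauck and Lozinski [9] become $(\log\log 1/h)^{1/d}$ layers, with the same convergence order and the same order of dimension.

Our spaces use the coefficient on $H^{-\theta}$ layers, which is more than the LOD needs. The next result, a quantitative counterpart of [20] for matrix coefficients, shows that a price of this kind is unavoidable.

**Proposition 4.** Consider (D) with $\Lambda\ge2$. There are $R_0,c>0$ and $f\in C_c^\infty(\Omega)$ with the following property. Let $H\le R\le R_0$. Let $A\mapsto X(A)$ be any rule producing spaces of local dimension at most $n$, such that $X(A)|_T$ depends only on $A|_{B(x_T,R)}$. Then, for some $A$, the best approximation error of $u_f$ in $X(A)$ is at least $(cH/R)^{n+d/2}$.

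Hence error $O(H)$ with bounded $n$ requires $R/H$ to grow like a power of $1/H$. With $n=O(\log\log 1/H)$, it must grow faster than every power of $\log(1/H)$.

**Scope.** Theorem 2 concerns the largest number of shape functions on an element. It does not exclude locally supported spaces of dimension $O(H^{-3})$ in which a few elements carry many functions. We do not prove a matching lower bound for (S). Constants depend on the contrast, and local problems are solved exactly.

## 2. One local space for many scales

Extend functions in $V$ by zero. Fix a centre $x\in\overline\Omega$ and write $B_r=B(x,r)$. In this section all radii are at most a constant $\bar R$, fixed in Section 4.2. Define
$$
V^\circ(B)=\{v\in V^\circ: v=0\text{ outside }B\},\qquad
\mathcal H(B)=\{h\in V^\circ: a(h,v)=0\ \ \forall v\in V^\circ(B)\},
$$
$$
N_r(v)^2=\|v\|_{B_r}^2+r^2\|\nabla v\|_{B_r}^2,\qquad
\operatorname{dist}_r(v,W)=\inf_{w\in W}N_r(v-w).
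$$
The seminorm $N_r$ increases with $r$. The space $\mathcal H(B)$ decreases as $B$ grows, and it depends only on the coefficients in $B$.

On a shape-regular simplex $S$ we use the standard linear right inverse of the divergence,
$$
\mathcal B_S:L^2_0(S)\to H^1_0(S)^d,\qquad \operatorname{div}\mathcal B_Sg=g,\qquad\|\nabla\mathcal B_Sg\|_S\le C\|g\|_S .
$$

The next proof uses the determinant comparison of Li and Wang [12], as does [10].

**Lemma 5.** For $L\ge2$ and $k\in\mathbb N$, there is $W\subset\mathcal H(B_{2^kr})$ with $\dim W\le CL^d$ and
$$
\operatorname{dist}_r(h,W)\le L^{-k/4}N_{2^kr}(h)\qquad\text{for all }h\in\mathcal H(B_{2^kr}).
$$
The dimension bound does not depend on $k$.

*Proof. Step 1.* We find an integer $m\le CL^d$, independent of $r$, such that
$$
N_r(v)^2\le L^{-1}N_{2r}(v)^2\tag{2}
$$
on a subspace of $\mathcal H(B_{2r})$ of codimension at most $m$.

Let $\delta\le1/2$, and take an auxiliary shape-regular quasi-uniform triangulation of $\Omega$ of size $\delta r$. At most $C\delta^{-d}$ of its simplices $S$ meet $B_{3r/2}$. Their union $U$ lies in $B_{2r}$. Let $0\le\eta\le1$ equal $1$ on $B_r$ and $0$ outside $B_{3r/2}$, with $|\nabla\eta|\le2/r$.

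On each of these simplices impose $\int_Sv=0$. For (S), impose also $\int_S\nabla\eta\cdot v=0$. Poincaré's inequality gives $\|v\|_U\le\delta r\|\nabla v\|_U$.

Set $b=0$ for (D) and $b=\sum_S\mathcal B_S(\nabla\eta\cdot v)$ for (S). Then $\eta v-b\in V^\circ(B_{2r})$ and $\|\nabla b\|_U\le C\delta\|\nabla v\|_U$. In the identity $a(v,\eta v-b)=0$, the term $\int\sigma\eta|v|^2$ is nonnegative. Therefore
$$
\Lambda^{-1}\|\nabla v\|_{B_r}^2\le Cr^{-1}\|v\|_U\|\nabla v\|_U+|a(v,b)|\le C\delta\|\nabla v\|_U^2 .
$$
Thus $N_r(v)^2\le C\delta N_{2r}(v)^2$, and $\delta=c/L$ gives (2).

*Step 2.* Suppose no space of dimension less than $2m$ has the asserted property. Then we can successively choose $h_1,\dots,h_{2m}\in\mathcal H(B_{2^kr})$ with
$$
N_{2^kr}(h_j)=1,\qquad \operatorname{dist}_r\big(h_j,\operatorname{span}(h_1,\dots,h_{j-1})\big)>L^{-k/4}.
$$
Let $D_i$ be their Gram determinant for the quadratic form $N_{2^ir}^2$. Then $D_0>L^{-km}$, and $D_k\le1$ by Hadamard's inequality. All these forms are positive definite on $Y=\operatorname{span}(h_j)$.

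By Step 1, $Y$ has an $m$-dimensional subspace on which $N_{2^{i-1}r}^2\le L^{-1}N_{2^ir}^2$. Extend an $N_{2^ir}$-orthonormal basis of this subspace to one of $Y$. Hadamard's inequality in this basis gives $D_{i-1}/D_i\le L^{-m}$. Hence $D_0\le L^{-km}$, a contradiction. ∎

**Lemma 6.** Fix $M\ge1$. Let $r_k=2^kr$, and let $1\le k_0\le K$ be integers. There is $W\subset\mathcal H(B_r)$, depending only on the coefficients in $B_{r_K}$, with $\dim W\le C(1+\log(K/k_0))$ and
$$
\operatorname{dist}_r(h,W)\le C2^{-Mk}N_{r_k}(h)\qquad\text{for all }k_0\le k\le K,\ h\in\mathcal H(B_{r_k}).\tag{3}
$$

*Proof.* Apply Lemma 5 with $L=2^{8M}$ to each $k'\in\{k_0,2k_0,4k_0,\dots\}$ with $k'\le K$. Let $W$ be the sum of the resulting spaces. Given $k$, choose $k'$ with $k'\le k<2k'$. Then $h\in\mathcal H(B_{r_{k'}})$, so
$$
\operatorname{dist}_r(h,W)\le2^{-2Mk'}N_{r_{k'}}(h)\le2^{-Mk}N_{r_k}(h).\qquad∎
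$$

We shall have $K\simeq\log(1/H)$. This is the source of the iterated logarithm.

## 3. The plane

**Proposition 7.** For (D) with $d=2$, Lemma 6 holds with $k_0=1$ and $\dim W\le C$.

We use generalized polynomials, in the spirit of Bers' formal powers [5]. Related functions serve as shape functions for smooth equations in [17]. Here we need an estimate for measurable coefficients that is uniform over all pairs of radii.

Let $A$ be defined on $\mathbb C=\mathbb R^2$. We use the following standard facts [1, Chapters 3, 5 and 16].

**(Q1)** An $A$-harmonic function $h$ on a disc has a conjugate $\tilde h$, whose gradient is $A\nabla h$ rotated by $\pi/2$. The conjugate is $(A/\det A)$-harmonic. The relation between $h$ and $\tilde h$ is equivalent to an equation for $F=h+i\tilde h$,
$$
F_{\bar z}=\mu_1F_z+\mu_2\overline{F_z},\qquad|\mu_1|+|\mu_2|\le\tfrac{\Lambda-1}{\Lambda+1}.\tag{4}
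$$
The functions $\mu_1,\mu_2$ depend only on $A$ and vanish where $A=I$.

**(Q2)** Every $H^1_{\rm loc}$ solution of (4), on a disc or on $\mathbb C$, has the form $\Phi\circ\phi$. Here $\phi$ is a $\Lambda$-quasiconformal homeomorphism of $\mathbb C$ and $\Phi$ is holomorphic. In particular, solutions obey the argument principle.

**(Q3)** If such a $\phi$ is normalized by $\phi(0)=0$ and $\min_{|z|=\rho}|\phi(z)|=1$, then $|\phi(z)|\le C(|z|/\rho)^{1/\Lambda}$ for $|z|\le\rho$.

**Lemma 8.** Suppose $A=I$ outside a bounded set, and fix $M\geq1$. There is a space $\mathcal P$ of $A$-harmonic functions on $\mathbb C$, with $\dim\mathcal P\le C$, such that
$$
\operatorname{dist}_r(h,\mathcal P)\le C(r/R)^MN_R(h)\tag{5}
$$
for every centre, all $0<r\le R$, and every $A$-harmonic $h\in H^1(B_R)$.

*Proof. The space.* Choose an integer $m\ge\Lambda M$. Let $\mathsf C$ and $\mathsf S$ be the Cauchy and Beurling transforms. Since $\mathsf S$ is an isometry of $L^2(\mathbb C)$, for each complex polynomial $P$ of degree at most $m$ the equation
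$$
g=\mu_1(P'+\mathsf Sg)+\mu_2\overline{(P'+\mathsf Sg)}
$$
has a unique solution $g\in L^2$. This solution has compact support. So $F_P=P+\mathsf Cg$ solves (4), and $F_P=P+O(1/|z|)$ at infinity. These functions form a real vector space $\mathcal F$ of dimension $2m+2$. Put $\mathcal P=\operatorname{Re}\mathcal F$.

If $P$ is constant, then $F_P=P$. Otherwise write $F_P=\Phi\circ\phi$. The entire function $\Phi$ tends to infinity at infinity, so it is a polynomial. Comparing winding numbers on large circles gives $\deg\Phi=\deg P$.

Thus a nonzero member of $\mathcal F$ has at most $m$ zeros. Evaluation at any $m+1$ distinct points is therefore a real-linear bijection $\mathcal F\to\mathbb C^{m+1}$.

*Interpolation.* Let the centre be $0$, and put $\rho=R/2$. By (Q3), every normalized quasiconformal map sends $B_{2r}$ into $\{|\zeta|\le\delta\}$, where $\delta=C(r/R)^{1/\Lambda}$. We may assume $\delta\le1/4$ and $2r\le\rho$, since otherwise the approximant $0$ gives (5).

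Let $G=h+i\tilde h$, where $\tilde h$ has mean zero on $B_R$. The local boundedness estimate for elliptic equations and Poincaré's inequality give
$$
\beta:=\sup_{B_\rho}|G|\le CR^{-1}N_R(h).
$$
Let $F\in\mathcal F$ agree with $G$ at $m+1$ distinct points of $B_r$.

*Stability.* We claim that $\sup_{B_\rho}|F|\le C\beta$. Assume $F\neq0$, and write $F=\Phi\circ\phi$ with $\phi$ normalized. Then $\phi(B_\rho)$ contains the unit disc and lies in a disc of radius $C$ about $0$.

The polynomial $\Phi$ has at most $m$ zeros $\zeta_j$. So there is $t\in[\frac12,\frac34]$ with $\big||\zeta_j|-t\big|\ge\frac1{8(m+1)}$ for all $j$. For $|\zeta|=t$ and $\zeta'\in\phi(B_\rho)$, it follows that $|\zeta'-\zeta_j|\le C|\zeta-\zeta_j|$. Multiplying over the zeros gives
$$
\sup_{B_\rho}|F|\le C\min_\gamma|F|,\qquad\gamma=\phi^{-1}(\{|\zeta|=t\}).
$$
The Jordan curve $\gamma$ lies in $B_\rho$ and encloses $B_r$. If $\min_\gamma|F|>\beta$, then $F-G$ has the same winding number along $\gamma$ as $F$, which is at most $m$. But $F-G$ solves (4) and has $m+1$ zeros inside $\gamma$. This contradiction proves the claim.

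*Decay.* Write $G-F=\Psi\circ\psi$ with $\psi$ normalized. On the unit disc, $\Psi$ is bounded by $C\beta$, and it has $m+1$ zeros of modulus at most $\delta$. Dividing by their Blaschke product gives $|G-F|\le C\beta(3\delta)^{m+1}$ on $B_{2r}$. By Caccioppoli's inequality,
$$
N_r(h-\operatorname{Re}F)\le C\|h-\operatorname{Re}F\|_{B_{2r}}\le Cr\beta\,(r/R)^{(m+1)/\Lambda}.
$$
This implies (5). ∎

*Proof of Proposition 7.* Replace $A$ by $I$ outside $\Omega\cap B(x,r_K)$. This changes none of the spaces $\mathcal H(B_{r_k})$.

*A centre $y\in\partial\Omega$.* Flatten the boundary near $y$ by a bi-Lipschitz chart, of uniform size and with uniform constants. Transport the coefficient to a half-disc, reflect it across the diameter, and extend it by $I$. Odd reflections of solutions that vanish on the boundary solve the reflected equation.

Apply Lemma 8 to that equation. The odd parts of the functions in $\mathcal P$ are again solutions, and they approximate odd functions at least as well. Transport them back and multiply by a fixed cutoff. For a constant $\rho_1>0$, this gives a space $W_y\subset\mathcal H(B(y,\rho_1))$ of bounded dimension.

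The space $W_y$ satisfies (5), with centre $y$, for all $h\in\mathcal H(B(y,R))$, $r\le R\le\bar R$ and $r\le\rho_1$. Indeed, the chart changes radii by bounded factors, and reducing $R$ to the size of the chart costs only a constant.

*A general centre $x$.* Let $y$ be a nearest boundary point, $D=|x-y|$ and $\varrho=\max(D,r)$. Take $h\in\mathcal H(B(x,R))$ with $r\le R\le r_K$, and put $R'=\min(R,\varrho)$.

If $R\ge4\varrho$ and $2\varrho\le\rho_1$, then
$$
B(x,\varrho)\subset B(y,2\varrho)\subset B(y,R/2)\subset B(x,R).
$$
So there is $w_1\in W_y\cap\mathcal H(B(x,R'))$ with
$$
N_{R'}(h-w_1)\le C(R'/R)^MN_R(h),
$$
where the norms are centred at $x$. In the remaining cases $R'/R\ge c$, and this inequality holds with $w_1=0$.

If $D\le2r$, then $R'\le2r$ and we are done. Otherwise $B(x,R')\subset\Omega$, and we apply Lemma 8 to $h-w_1$ with radii $r$ and $R'$. We multiply the approximant by a fixed cutoff $\eta$, equal to $1$ on $B_r$ and supported in $B_{2r}$. So we may take $W=W_y\cap\mathcal H(B_r)$ in the first case, and $W=(W_y+\eta\mathcal P)\cap\mathcal H(B_r)$ in the second. ∎

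## 4. Proof of Theorem 1

### 4.1 A stable direct decomposition

For (D), put $Z=V$ and $\mathcal Cv=v$. For (S), we use the space $Z=\{v\in V:\operatorname{div}v\in Q_H\}$ of [9], and put
$$
\mathcal Cv=v-\sum_{S\in\mathcal T}\mathcal B_S(\operatorname{div}v-\Pi\operatorname{div}v).
$$
Then $\mathcal C$ maps $V$ to $Z$, and $\|\nabla\mathcal Cv\|_S\le C\|\nabla v\|_S$. It leaves $v$ unchanged on each element where $\operatorname{div}v$ is constant.

A partition of unity could produce nearly dependent basis functions. We use successive extensions instead, an idea related to [7].

**Lemma 9.** There is a coefficient-independent direct decomposition $Z=\bigoplus_TZ_T$, with functions in $Z_T$ supported in $\omega_T$, whose projections satisfy
$$
\|\nabla\pi_Tv\|_\Omega\le CH^{-1}N_{r_*}(v).\tag{6}
$$
Here the centre is $x_T$, and $r_*=C_*H$ with $C_*\ge1$ depending only on $c_0$ and $d$.

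*Proof.* Colour the elements with a bounded number $J$ of colours, so that distinct elements of the same colour are disjoint. Let $Z^{j}$ consist of the $v\in Z$ that vanish on all elements of colour less than $j$.

For $T$ of colour $j$, let $Y_T=\{v\in Z^j:v=0\text{ outside }\omega_T\}$. Let $Z_T$ be the orthogonal complement of $\{v\in Y_T:v|_T=0\}$ in $Y_T$, for the inner product $(\nabla\cdot,\nabla\cdot)$. A member of $Z_T$ is determined by its restriction to $T$.

Let $\eta_T$ be the sum of the hat functions of the vertices of $T$. For $v\in Z^j$, the function $\mathcal C(\eta_Tv)$ lies in $Y_T$ and equals $v$ on $T$. Its orthogonal projection $E_Tv$ onto $Z_T$ also equals $v$ on $T$. With $|||v|||_U^2=\|\nabla v\|_U^2+H^{-2}\|v\|_U^2$, Friedrichs' inequality gives
$$
|||E_Tv|||_\Omega\le C|||v|||_{\omega_T}.\tag{7}
$$

Given $v^1=v\in Z$, define recursively
$$
\pi_Tv=E_Tv^j\quad(T\text{ of colour }j),\qquad v^{j+1}=v^j-\sum_{T\text{ of colour }j}\pi_Tv.
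$$
Then $v^{j+1}\in Z^{j+1}$. Thus $v^{J+1}=0$ and $v=\sum_T\pi_Tv$. Each step enlarges the domain of dependence by at most two layers, so at most $J$ applications of (7) give (6).

Finally, suppose $\sum_Tv_T=0$ with $v_T\in Z_T$. On an element $T$ of colour $1$, only $v_T$ can be nonzero. Hence $v_T|_T=0$, and so $v_T=0$. Induction over the colours shows that the sum is direct. ∎

### 4.2 The local spaces

Set
$$
r=2^{4(s+1)}r_*,\qquad r_k=2^kr,\qquad K=\lceil\theta\log_2(1/H)\rceil,\qquad M=\frac{s+2}\theta+d+1 .
$$
Then $r_K\le\bar RH^{1-\theta}$, where $\bar R=2^{4s+5}C_*$. We choose $L\ge2$ and $1\le k_0\le K$ in Section 4.3.

Fix $T$ and write $B^k=B(x_T,r_k)$. Let $G_kg\in V^\circ(B^k)$ solve $a(G_kg,v)=(g,v)$ for all $v\in V^\circ(B^k)$. Friedrichs' inequality gives
$$
N_{r_k}(G_kg)\le Cr_k^2\|g\|_{B^k}.\tag{8}
$$

Let $\mathbb P_{s-1}$ be the polynomials of degree at most $s-1$, with $\mathbb P_{-1}=\{0\}$. Let $\mathbb D$ be the piecewise polynomials of degree at most $s$ on a Cartesian grid of side $H/L$. For (S) both are vector-valued. Define
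$$
W_T=G_K\mathbb P_{s-1}+G_0\mathbb D+W^{\rm far}+W^{\rm near}.
$$
Here $W^{\rm far}\subset\mathcal H(B^0)$ comes from Lemma 6 or Proposition 7. The space $W^{\rm near}$ comes from Lemma 5 with inner radius $r_*$ and $k=4(s+1)$, so that
$$
\operatorname{dist}_{r_*}(h,W^{\rm near})\le L^{-(s+1)}N_r(h)\qquad\text{for all }h\in\mathcal H(B^0).\tag{9}
$$
We have $\dim W_T\le C(L^d+\log(K/k_0))$. The logarithm is absent for planar diffusion.

**Lemma 10.** With $b=s+2+d$, and with the $T$-th norm centred at $x_T$,
$$
\Big(\sum_T\operatorname{dist}_{r_*}(u,W_T)^2\Big)^{1/2}\le C\,2^{bk_0}H\,(H/L)^{s+1}\|f\|_{H^s}.
$$

*Proof.* Extend $f$ boundedly to $H^s(\mathbb R^d)$. Fix $T$, and let $q_k$ be the $L^2(B^k)$-projection of $f$ onto $\mathbb P_{s-1}$. Then $\|f-q_k\|_{B^k}\le Cr_k^s|f|_{H^s(B^k)}$. For $1\le j\le k$, scaling of polynomials gives
$$
\|q_j-q_{j-1}\|_{B^k}\le C2^{(k-j)(s-1+d/2)}r_j^s|f|_{H^s(B^k)}.
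$$
Summing over $j$ gives $\|f-q_0\|_{B^k}\le C2^{k(s+d/2)}H^s|f|_{H^s(B^k)}$. By (8), the functions $z_k=G_k(f-q_0)$ therefore satisfy
$$
N_{r_k}(z_k)\le C2^{k(s+2+d/2)}H^{s+2}|f|_{H^s(B^k)}.
$$
Each point lies in at most $C2^{kd}$ of the balls $B(x_T,r_k)$. Hence
$$
\Big(\sum_TN_{r_k}(z_k)^2\Big)^{1/2}\le C2^{bk}H^{s+2}\|f\|_{H^s}.\tag{10}
$$
In the same way, (8) and $\|u\|_{H^1}\le C\|f\|_\Omega$ give
$$
\Big(\sum_TN_{r_K}(u-G_Kf)^2\Big)^{1/2}\le C2^{Kd/2}\|f\|_{H^s}.\tag{11}
$$

Now write $u=G_Kq_0+z_0+h$, where
$$
h=(z_{k_0}-z_0)+\sum_{k=k_0}^{K-1}(z_{k+1}-z_k)+(u-G_Kf).
$$
The first term lies in $\mathcal H(B^0)$, the $k$-th summand in $\mathcal H(B^k)$, and the last term in $\mathcal H(B^K)$. Approximate the first term by zero and the others by (3). Since $M\ge b+1$ and $2^{-(M-d/2)K}\le H^{s+2}$, estimates (10) and (11) give
$$
\Big(\sum_T\operatorname{dist}_r(h,W^{\rm far})^2\Big)^{1/2}\le C2^{bk_0}H^{s+2}\|f\|_{H^s}.
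$$
The remainder still lies in $\mathcal H(B^0)$. By (9), a further approximation from $W^{\rm near}$ gains the factor $L^{-(s+1)}$ in the norm $N_{r_*}$.

It remains to approximate $z_0$. Let $\Pi_L$ be the $L^2$-projection onto $\mathbb D$. We use $G_0(\Pi_Lf-q_0)\in W_T$, whose error is $G_0(f-\Pi_Lf)$. For $v\in V^\circ(B^0)$,
$$
(f-\Pi_Lf,v)=(f-\Pi_Lf,v-\Pi_Lv)_{\mathbb R^d}\le C(H/L)^{s+1}|f|_{H^s(B^1)}\|\nabla v\|_\Omega.
$$
So the error has $N_r$-norm at most $CH(H/L)^{s+1}|f|_{H^s(B^1)}$. Summing the squares over $T$ completes the proof. ∎

### 4.3 The global space

For (D), let $X^0=\{0\}$. For (S), let $X^0$ be the image under $\mathcal C$ of the Bernardi–Raugel space. That space consists of continuous piecewise affine fields and normal face bubbles, and it is uniformly inf-sup stable with $Q_H$ [4]. Define
$$
X_T=\pi_T(W_T+X^0),\qquad X=\bigoplus_TX_T .
$$
Then $X\supset X^0$. By (6), $\pi_Tv$ depends only on $v|_{B(x_T,r_*)}$, so $\dim\pi_TX^0\le C$. Property 5 holds by construction.

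*Dimension.* Take $L=c_1n^{1/d}$. For planar diffusion take $k_0=1$. Otherwise take $k_0=\lceil\varepsilon K/b\rceil$ with $\varepsilon=e^{-c_1n}$, so that
$$
\log(K/k_0)\le\log b+c_1n,\qquad 2^{bk_0}\le CH^{-\varepsilon}.
$$
Only boundedly many $X_{T'}$ contribute to $X|_T$. So property 1 holds if $c_1$ is small and $n_0$ is large.

*Approximation.* Let $w_T\in W_T$ be the approximants of Lemma 10, and put $v=\sum_T\pi_Tw_T\in X$. Then $u-v=\sum_T\pi_T(u-w_T)$. Bounded overlap, (6) and Lemma 10 bound $\|\nabla(u-v)\|_\Omega$ by the right side of (1). For (D), Céa's lemma gives property 2.

*Stokes.* Since $\operatorname{div}\mathcal Cv=\Pi\operatorname{div}v$, the pair $X^0\times Q_H$ is uniformly stable. Hence so is $X\times Q_H$. The pair $(u,\Pi p)$ solves the mixed problem on $Z\times Q_H$, so standard mixed theory [6] gives
$$
\|\nabla(u-u_H)\|_\Omega+\|\Pi p-p_H\|_\Omega\le C\inf_{v\in X}\|\nabla(u-v)\|_\Omega .
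$$
The function $\operatorname{div}u_H$ belongs to $Q_H$ and is orthogonal to it, so it vanishes.

Define $p'|_T\in L_0^2(T)$ by
$$
(p',g)_T=a(u_H,\mathcal B_Tg)-(f,\mathcal B_Tg)\qquad\text{for all }g\in L^2_0(T).
$$
The function $p-\Pi p$ satisfies the same identity with $u$ in place of $u_H$. Thus $\|p-\Pi p-p'\|_\Omega\le C\|u-u_H\|_{H^1}$, and $p_H+p'$ is the required pressure.

*Conditioning.* For $v=\sum_Tv_T$ with $v_T\in X_T$, we have $v_T=\pi_Tv$. Bounded overlap, (6) and Friedrichs' inequality on $\Omega$ give
$$
cH^2\sum_Ta(v_T,v_T)\le a(v,v)\le C\sum_Ta(v_T,v_T).
$$
This is property 4, and Theorem 1 is proved. ∎

## 5. Proof of Theorem 2

We first recall the classical width bound. Take $A=I$. A space $X$ of local dimension $n$ has dimension at most $CnH^{-3}$. So $\Omega$ contains more than $\dim X$ disjoint translates of a fixed bump, rescaled to radius $\lambda\simeq Hn^{-1/3}$. On their span, $\|\Delta u\|_{H^s}\le C\lambda^{-s-1}\|\nabla u\|_\Omega$. Some nonzero $u$ in the span has gradient orthogonal to all piecewise gradients from $X$. Hence
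$$
E_s\ge c(Hn^{-1/3})^{s+1}.
$$
If $n>\frac15\log\log(1/H)$, then $H^{-\exp(-8n)}\le e$ and the theorem follows. From now on, assume $n\le\frac15\log\log(1/H)$.

We surround one element by $m=n+1$ nested shells. In each shell a different angular mode decays slowly towards the centre. All $m$ modes then reach the central element with large amplitude.

Changing the decay rates of Fourier modes is familiar from counterexamples to unique continuation [18]. Here we exchange the modes by a twist of the sphere. This keeps them exactly decoupled and keeps the contrast independent of $m$.

### 5.1 A twist of the sphere

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $P=\mathbb T^2/(\xi\sim-\xi)$. The surface $P$ consists of two squares glued along their boundaries. Mapping each square to a hemisphere gives a bi-Lipschitz homeomorphism $\kappa:P\to\mathbb S^2$. The area-preserving shear
$$
\Sigma(\xi_1,\xi_2)=(\xi_1+2\xi_2,\ \xi_2)
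$$
acts on both $\mathbb T^2$ and $P$.

**Lemma 11.** There are maps $\Sigma_\beta:P\to P$, $0\le\beta\le1$, with $\Sigma_0=\mathrm{id}$ and $\Sigma_1=\Sigma$, such that $(\beta,\xi)\mapsto(\beta,\Sigma_\beta\xi)$ is a bi-Lipschitz homeomorphism of $[0,1]\times P$.

*Proof.* Let $g$ be odd and Lipschitz on $[-\pi,\pi]$, with $g(\pi)=2\pi$. Then $\xi\mapsto(\xi_1+g(\xi_2),\xi_2)$ defines a bi-Lipschitz homeomorphism of $P$. Interpolate linearly between $g(t)=2t$ and the odd function equal to $\min(4t,2\pi)$ for $t\ge0$. This deforms $\Sigma$ into a map that is the identity on $\{|\xi_2|\ge\pi/2\}$.

The other half of $P$ consists of two rectangles glued along three sides, so it is bi-Lipschitz to the closed unit disc. There the map becomes a bi-Lipschitz homeomorphism $\phi$ fixing the boundary pointwise. Extend $\phi$ by the identity to the plane and use Alexander's isotopy
$$
\phi_\beta(z)=\beta\phi(z/\beta),\qquad\phi_0=\mathrm{id}.
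$$
Its $z$-derivative is bounded. Its $\beta$-derivative, $\phi(z/\beta)-D\phi(z/\beta)z/\beta$, is bounded for $|z|\le\beta$ and vanishes elsewhere. The inverse has the same form. Concatenating the two deformations proves the lemma. ∎

### 5.2 The coefficient

Put $\rho=c_0H$. For small $H$, choose an element $T$ with $B(x_T,\rho^{1/2})\subset\Omega$, and translate so that $x_T=0$. Then $B_\rho\subset T$. Define
$$
t_j=\tfrac12\,100^{\,j-m}\log(1/\rho),\qquad\tau_j=t_j/2\qquad(1\le j\le m).
$$
Thus $\tau_1=\frac14 100^{-n}\log(1/\rho)$. Since $\log100<5$, we have $\tau_1/m\to\infty$ as $H\to0$, uniformly in our range of $n$. In particular, we may assume $\tau_1\ge48m$.

Let $I_1=(-\infty,t_1]$ and $I_j=[t_{j-1},t_j]$ for $j\geq2$. For $t\in I_j$ and $\xi\in\mathbb T^2$, put
$$
\zeta=\Sigma^j\xi,\qquad\beta(t)=\max(0,\,t-t_j+1),\qquad\Theta(t,\xi)=\rho e^t\kappa(\Sigma_{\beta(t)}\zeta).
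$$
The definitions agree at $t=t_j$, because $\Sigma_1\Sigma^j=\Sigma^{j+1}$. So $\Theta$ is locally Lipschitz. It covers the punctured ball of radius $\rho^{1/2}$ twice, except along four curves.

On $I_j\times\mathbb T^2$, let $\mathsf J$ be the Jacobian matrix of $\Theta$ with respect to $(t,\zeta)$. By Lemma 11, its singular values are comparable to $\rho e^t$ almost everywhere, with absolute constants. Define
$$
A\circ\Theta=\frac{2\rho e^t}{|\det\mathsf J|}\ \mathsf J\operatorname{diag}\big(1,\tfrac5{16},\tfrac5{16}\big)\mathsf J^{\mathsf T},
$$
and set $A=I$ outside the ball. The right side is unchanged under $\zeta\mapsto-\zeta$, so $A$ is well defined. It is symmetric, and its ellipticity bounds are absolute constants.

For $u,v\in H^1_0(\Omega)$, with $v$ compactly supported in the punctured ball, write $U=u\circ\Theta$ and $\tilde V=v\circ\Theta$. Changing variables gives
$$
a(u,v)=\rho\int\!\!\int_{\mathbb T^2}e^t\Big(U_t\tilde V_t+\tfrac5{16}\nabla_\zeta U\cdot\nabla_\zeta\tilde V\Big)\,d\xi\,dt .\tag{12}
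$$
The pullbacks lie in $H^1_{\rm loc}$ by approximation with smooth functions, since the norms are comparable on compact $t$-intervals.

Consider the modes
$$
e_i(\xi)=\cos(\xi_1+2i\xi_2),\qquad i=1,\dots,m.
$$
They are even, mutually orthogonal and of mean zero. On $I_j$ we have $e_i=\cos(\zeta_1+2(i-j)\zeta_2)$.

Put $y_i(t)=\int_{\mathbb T^2}Ue_i\,d\xi$, and take $\tilde V=\varphi(t)e_i$ with $\varphi\in C_c^\infty(-\infty,t_m)$. This corresponds to a Lipschitz test function $v$, and (12) becomes
$$
a(u,v)=\rho\int e^t(y_i'\varphi'+q_iy_i\varphi)\,dt,\qquad q_i=\tfrac5{16}\big(1+4(i-j)^2\big)\ \text{ on }I_j.\tag{13}
$$
Away from the source, therefore, $y_i''+y_i'=q_iy_i$.

### 5.3 Growth of the modes

Let $\alpha_l>0$ solve $\alpha_l^2+\alpha_l=\frac5{16}(1+4l^2)$. Then
$$
\alpha_0=\tfrac14,\qquad\tfrac34\le\alpha_l\le\tfrac14+2|l|\quad(l\ne0).
$$
Let $Y_i$ be the $C^1$ solution of $Y''+Y'=q_iY$ that equals $e^{\alpha_{i-1}t}$ on $I_1$. Since $(e^tY_i')'=q_ie^tY_i$, both $Y_i$ and $Y_i'$ are positive.

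**Lemma 12.** We have $Y_j(\tau_j)\le e^{\tau_j/3}$, and $Y_i(\tau_j)\ge\frac12e^{2\tau_j/3}$ for $i\ne j$.

*Proof.* On $(-\infty,t_j]$, let $\alpha(t)=\alpha_{j-l}$ for $t\in I_l$. This step function is nonincreasing. The function $g=Y_j'/Y_j$ equals $\alpha$ on $I_1$ and satisfies
$$
g'=-(g-\alpha)(g+\alpha+1).
$$
Hence $g\ge\alpha$ and $g-\alpha\le-g'$. Since $Y_j(0)=1$,
$$
\log Y_j(\tau_j)\le g(0)+\int_0^{\tau_j}\alpha\,dt
\le2m+\frac{\tau_j}4+\sum_{l<j}2(j-l)t_l
\le\Big(\frac1{24}+\frac14+\frac{400}{99^2}\Big)\tau_j\le\frac{\tau_j}3 .
$$

Now let $i\ne j$. Put $t'=\tau_j/50$ and $\alpha=\alpha_{i-j}\ge\frac34$. Then $[t',\tau_j]\subset I_j$, $Y_i(t')\ge1$ and $Y_i'(t')\ge0$. Solving the constant-coefficient equation gives
$$
Y_i(\tau_j)\ge\frac{1+\alpha}{1+2\alpha}\,e^{\alpha(\tau_j-t')}\ge\tfrac12e^{2\tau_j/3}.\qquad∎
$$

### 5.4 The sources

Define $\psi$ on $\mathbb S^2$ by $\psi(\kappa(\zeta))=\cos\zeta_1$. Fix a smooth function $F(x)=F_1(|x|)F_2(x/|x|)$, where $F_1\in C_c^\infty(1,e)$ is nonnegative and nonzero, and $\int_{\mathbb S^2}F_2\psi>0$. Put
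$$
R_j=\rho e^{\tau_j},\qquad f_j(x)=R_j^{-2}F(x/R_j),\qquad u_j=u_{f_j}.
$$
Scaling and Sobolev's inequality give
$$
\|f_j\|_{H^s}\le CR_j^{-s-1/2},\qquad\|\nabla u_j\|_\Omega\le C\|f_j\|_{L^{6/5}}\le CR_j^{1/2}.\tag{14}
$$
Let $y_{ij}$ be the function $y_i$ associated with $u_j$, and put $b_{ij}=y_{ij}(0)$.

**Lemma 13.** For small $H$,
$$
b_{jj}\ge ce^{-\tau_j/3},\qquad|b_{ij}|\le Ce^{-2\tau_j/3}\quad(i\ne j).\tag{15}
$$

*Proof.* For $u\in H^1(\mathbb R^3)$, integration along rays and the Cauchy–Schwarz inequality give $\int_{\mathbb S^2}|u(r\omega)|^2d\omega\le r^{-1}\|\nabla u\|^2_{\mathbb R^3}$. Since $\Sigma$ preserves area, (14) yields
$$
|y_{ij}(t)|\le Ce^{-(t-\tau_j)/2}.\tag{16}
$$

For $t\le\tau_j$, the function $y_{ij}$ solves the homogeneous equation. As $t\to-\infty$, estimate (16) excludes the solution $e^{-(1+\alpha_{i-1})t}$. Hence $y_{ij}=b_{ij}Y_i$ for $t\le\tau_j$. By (16) and Lemma 12, it remains only to show that $y_{jj}(\tau_j)\ge c$.

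Put $w(z)=e^{z/2}y_{jj}(\tau_j+z)$ for $|z|\le\tau_j/2$. On this interval $\tau_j+z\in I_j$ and $\beta=0$. Equation (13) gives
$$
-w''+\tfrac9{16}w=k(z),\qquad k(z)=e^{5z/2}F_1(e^z)\int_{\mathbb S^2}F_2\psi .
$$
The function $k$ is fixed, nonnegative, nonzero and compactly supported. So $w_*=\frac23e^{-3|\cdot|/4}*k$ is a fixed bounded solution, and $w_*(0)>0$.

By (16), $w-w_*$ is a uniformly bounded solution of the homogeneous equation on $|z|\le\tau_j/2$. Therefore
$$
|w(0)-w_*(0)|\le C/\cosh(3\tau_j/8).
$$
For small $H$, this gives $y_{jj}(\tau_j)=w(0)\ge w_*(0)/2$. ∎

### 5.5 Conclusion

For $v\in H^1(B_\rho)$, define
$$
\mathcal Ov=\Big(\int_{\mathbb T^2}v(\Theta(0,\xi))\,e_i(\xi)\,d\xi\Big)_{i=1}^m\in\mathbb R^m .
$$
Then $(\mathcal Ou_j)_i=b_{ij}$. The $e_i$ are orthogonal and have mean zero, so the Bessel, trace and Poincaré inequalities give
$$
|\mathcal Ov|\le C\rho^{-1/2}\|\nabla v\|_{B_\rho}.
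$$

Let $\dim X|_T\le n=m-1$. Choose a unit vector $\lambda\in\mathbb R^m$ orthogonal to $\mathcal O(X|_T)$. Choose $j$ maximizing $|\lambda_j|$, so that $|\lambda_j|\ge m^{-1/2}$. For every $v\in X$, estimate (15) gives
$$
C\rho^{-1/2}\|\nabla(u_j-v)\|_T\ge\Big|\sum_i\lambda_ib_{ij}\Big|
\ge|\lambda_j|\big(ce^{-\tau_j/3}-Cme^{-2\tau_j/3}\big)\ge c'm^{-1/2}e^{-\tau_j/3}.
$$
Together with (14) and $\tau_j\ge\tau_1\ge48m$, this yields
$$
\frac{\|\nabla(u_j-v)\|_T}{\|f_j\|_{H^s}}
\ge cm^{-1/2}\rho^{s+1}e^{(s+1/6)\tau_j}
\ge c\rho^{s+1}e^{\tau_1/7}
=c\rho^{\,s+1-100^{-n}/28}.
$$
Since $100^{-n}/28\ge e^{-8n}$, Theorem 2 follows for matrix coefficients.

To pass to scalar coefficients we use the theorem of Marino and Spagnolo [16]. For every bounded, symmetric, uniformly elliptic $A$, it provides scalar coefficients $a_k$ whose Dirichlet solutions converge weakly in $H_0^1(\Omega)$ to those of $A$, for every source. Their values lie in an interval $[\Lambda_0^{-1},\Lambda_0]$ that depends only on the dimension and the ellipticity bounds of $A$.

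The finitely many numbers $b_{ij}$ are weakly continuous functionals of the solutions. So (15) holds for some $a_k$, with constants changed by a factor of two. It also holds for a mollification of $a_k$, since bounded almost-everywhere convergence of coefficients implies convergence of solutions. The conclusion above used only (15) and the bound on $\|f_j\|_{H^s}$. This proves Theorem 2. ∎

**Remark.** Outside $B(x_T,\rho^{1/2})$, the argument uses only the ellipticity bounds of $A$. Given meshes with $H\to0$, one can place the constructions for a subsequence in disjoint balls. This produces a *single* matrix coefficient for which no family of bounded local dimension attains the rate $H^{s+1}$, for any $s$.

## 6. Proof of Proposition 4

As in [20], we vary the coefficient where the rule cannot see it.

Fix $u_0\in C_c^\infty(\Omega)$ equal to $x_1$ on a ball $D$, and put $f=-\Delta u_0$. If $R_0$ is small, there are at least $cR^{-d}$ elements $T$ with disjoint balls $B(x_T,2R)\subset D$.

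Let $\eta$ be a cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. With $y=(x-x_T)/R$, define
$$
\phi_{T,0}=0,\qquad\phi_{T,j}=\delta^jR\,\eta(y)(y_1+iy_2)^j\quad(1\le j\le n+1).
$$
Fix $\delta>0$ so small that $|\nabla\phi_{T,j}|\le1/20$ for all $j$.

For any choice of indices $j(T)$, put
$$
u=u_0+\sum_T\operatorname{Re}\phi_{T,j(T)},\qquad
J=\nabla u_0+\sum_T\nabla^\perp\operatorname{Im}\phi_{T,j(T)} .
$$
Here $\nabla^\perp=(\partial_2,-\partial_1)$, with a third component $0$ if $d=3$. Then $-\operatorname{div}J=f$.

Let $g=\nabla u$ and $e=J-g$. By the Cauchy–Riemann equations, $e$ vanishes outside the annuli $R<|x-x_T|<2R$. On these annuli, $|e|\le1/10$ and $|g|\ge19/20$. Define there
$$
A=I+\frac{e\otimes g+g\otimes e}{|g|^2}-\frac{(e\cdot g)\,g\otimes g}{|g|^4},
$$
and put $A=I$ elsewhere. Then $Ag=J$ and $\frac12\le A\le2$, so $u=u_f$ for this coefficient. Moreover, $X(A)|_T=X(I)|_T$ for every selected $T$, whatever the indices are.

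Let $\rho=c_0H$. The $n+1$ fields $\nabla\operatorname{Re}\phi_{T,j}$, $j\ge1$, are orthogonal in $L^2(B(x_T,\rho))$. Their norms are at least $c\delta^j\rho^{d/2}(\rho/2R)^{j-1}$.

An orthogonal projection of rank at most $n$ has trace at most $n$. So one of these fields has relative distance at least $(n+1)^{-1/2}$ from the gradients of $X(I)|_T$. By the triangle inequality, either this index or the index $0$ gives an error on $T$ of at least $c^{n+1}H^{d/2}(H/R)^n$.

Make this choice for each selected $T$. Summing the squares over the $cR^{-d}$ selected elements gives an error of at least $(cH/R)^{n+d/2}$. ∎
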